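\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Rd}{\mathbf{R}^d}
\newcommand{\cB}{\overline{B}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Intersection exponents and cut times\\ of stable processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exact power asymptotics for non-intersection probabilities of
isotropic $\alpha$-stable processes in $\Rd$, $\alpha<d<2\alpha$. The
intersection exponents are real analytic, strictly concave and bounded.
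They give the Hausdorff dimension of the set of cut times and the
dimension of the equilibrium measure of the trajectory.
\end{abstract}

\footnotetext{2020 {\it MS Classification}\/: 60G52, 60G17 (Primary),
60J45, 31B15, 28A78 (Secondary).\\
{\it Key words and phrases}\/: stable process, intersection exponent,
cut time, equilibrium measure.}

\section{Main results and introduction}

Let $0<\alpha<2$ and $\alpha<d<2\alpha$. Let $X$ be the isotropic
$\alpha$-stable L\'evy process in $\Rd$. The restriction on $d$ means that
$X$ is transient and that two independent trajectories can meet \cite{T}.
We ask how unlikely it is that trajectories started close together avoid
each other. For Brownian motion the answer is given by the intersection
exponents, which also determine the dimension of the set of cut times
\cite{L96}. As far as we know, the corresponding problems for stable
processes have been open.

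Let $B_r=\{|x|<r\}$ and $\tau_r=\inf\{t\ge0:|X_t|\ge r\}$. We write
$S[s,t]$ for the closure of $\{X_u:s\le u\le t\}$ and $S_r$ for the closure
of $\{X_u:0\le u<\tau_r\}$. For compact $K$ we define the
{\it escape probability}
$$
Z_x(K)=\pr_x(X_t\notin K\mbox{ for all }t\ge0)\,,\qquad Z(K)=Z_0(K)\,.
$$
Consider $k$ independent copies $X^1,\ldots,X^k$ of the process, started
at $\bx=(x^1,\ldots,x^k)$, and let
$$
K_R=S^1_R\cup\ldots\cup S^k_R\,.
$$
For integer $\lambda$, the moment $\ex_\bx Z(K_R)^\lambda$ is the
probability that $\lambda$ further trajectories, started at $0$, all miss
$K_R$. We allow every real $\lambda>0$ and an arbitrary initial obstacle.

\begin{theorem}\label{th:asym}
Let $k\ge1$ and $\lambda>0$. There are $\xi_k(\lambda)\ge0$, $\delta>0$ and
$C$, depending only on $d,\alpha,k,\lambda$, with the following property.
If $K\subset\cB_1\setminus\{0\}$ is compact and $1\le|x^i|\le2$ for all $i$,
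then for some $h(K,\bx)\in[C^{-1},C]$,
$$
\left|R^{\xi_k(\lambda)}\,\frac{\ex_\bx Z(K\cup K_R)^\lambda}{Z(K)^\lambda}
-h(K,\bx)\right|\le CR^{-\delta}\,,\qquad R\ge1\,.
$$
\end{theorem}

We call $\xi_k(\lambda)$ the {\it intersection exponents}.

\begin{theorem}\label{th:xi}
The function $\xi_k$ is real analytic, strictly increasing and strictly
concave on $(0,\infty)$. It satisfies $\xi_k(0+)=0$ and
$\xi_k(\lambda)<k\alpha$. For positive integers $k,l$ we have
$\xi_k(l)=\xi_l(k)$, and $\xi_2(1)=2\alpha-d$.
\end{theorem}

Differentiability of $\xi_2$ has a geometric consequence. Recall that
$S[0,1]$ has Hausdorff dimension $\alpha$. Let $\omega$ be its equilibrium
measure for the Riesz kernel $|x-y|^{\alpha-d}$.

\begin{theorem}\label{th:eq}
Almost surely, for $\omega$-almost every $x$,
$$
\lim_{r\to0}\frac{\log\omega(B(x,r))}{\log r}=d-\alpha+\xi_2'(1)\,.
$$
This number lies strictly between $d-\alpha$ and $\alpha$.
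\end{theorem}

We say that $t\in(0,1)$ is a {\it cut time}\/ if
$S[0,s]\cap S[u,1]=\emptyset$ whenever $s<t<u$. Let $\mathcal T$ be the set
of cut times. Below $S'$ refers to an independent copy $X'$ of $X$, and
$\dim$ is Hausdorff dimension.

\begin{theorem}\label{th:cut}
Let $\xi=\xi_1(1)$. If $X_0=x$, $X_0'=0$ and $0<|x|\le T^{1/\alpha}/2$, then
\begin{equation}\label{eq:time}
C^{-1}|x|^\xi T^{-\xi/\alpha}\le\pr(S[0,T]\cap S'[0,T]=\emptyset)
\le C|x|^\xi T^{-\xi/\alpha}\,,
\end{equation}
where $C$ depends only on $d$ and $\alpha$. Almost surely,
$$
\dim\mathcal T=1-\xi/\alpha\,,\qquad
\dim X(\mathcal T)=\alpha-\xi\in(d-\alpha,\,d/2)\,.
$$
\end{theorem}

The closest earlier results concern Brownian motion in dimensions two and
three. Burdzy \cite{Bu} proved that cut points exist. Lawler \cite{L96,L98}
proved separation lemmas, estimates up to constants and strict concavity of
the exponents, and he related the exponents to cut times and to harmonic
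measure. In the plane Lawler, Schramm and Werner computed the exponents and
proved their analyticity \cite{LSW1,LSW2}. In dimension three exact
asymptotics for two paths are due to Lawler and Vermesi \cite{LV}, and
analyticity to Gao, Li, Li, Liu and Liu \cite{G}. Our passage from exponents
to dimensions follows Lawler's scheme. For fractal properties of L\'evy
processes in general we refer to \cite{X}.

Jumps change both the results and the proofs. In the Brownian case
$\xi_k$ is unbounded, and no estimate like Theorem~\ref{th:asym} can be
uniform in $K$, because $K$ may almost enclose a starting point together
with $0$. On the other hand, a stable trajectory can skip any number of
scales in one jump, and the weight $Z^\lambda$ favors such jumps. We have to
show that they remain exponentially rare in the number of scales skipped.
This is the role of the strict inequality $\theta<\alpha$ in
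Lemma~\ref{l:harnack}.

We use techniques developed for the boundary Harnack principle of the
fractional Laplacian. The averaging (\ref{eq:avg}) is due to Bogdan
\cite{B97}. The estimate (\ref{eq:dynkin}) and Lemma~\ref{l:cone} are
variants of Lemmas~5 and~7 of Bogdan, Kulczycki and Kwa\'snicki \cite{BKK},
see also \cite{SW}. We need a power rate in the oscillation estimate
\cite[Lemma~8]{BKK}, and we get it from a cone of logarithmically Lipschitz
functions, as is usual for transfer operators \cite{Li}. The expansion in
Section~\ref{sec:renewal} adapts the regenerative representation of
one-dimensional Gibbs states due to Lalley \cite{La} and Berbee \cite{Be}.

Section~\ref{sec:prel} collects standard facts. In Section~\ref{sec:escape}
we estimate escape probabilities of deterministic sets, and in
Section~\ref{sec:exp} we estimate their moments up to constants.
Theorem~\ref{th:asym} and analyticity are proved in
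Section~\ref{sec:renewal}, Theorems~\ref{th:xi} and~\ref{th:eq} in
Section~\ref{sec:eq}, and Theorem~\ref{th:cut} in Section~\ref{sec:cut}.
Section~\ref{sec:misc} contains concluding remarks.

\section{Preliminaries}\label{sec:prel}

Constants $c,C>0$ may change from line to line. They depend on
$d,\alpha,k,\lambda$ and on other explicitly fixed parameters, but never on
the compact sets involved. We write $f\asymp g$ if $cg\le f\le Cg$. We let
$\la{x}=\max(1,|x|)$ and $A(r,R)=\cB_R\setminus B_r$. The L\'evy density and
the potential kernel of $X$ are denoted by $\nu(y)$ and $G(x,y)$. They are
constant multiples of $|y|^{-d-\alpha}$ and $|x-y|^{\alpha-d}$. We put
$$
\Lambda_r w=\int_{|y|\ge r}w(y)\nu(y)\,dy\,.
$$
Our references for potential theory are \cite{BGR,Lk}.

For compact $K$ let $\sigma_K=\inf\{t\ge0:X_t\in K\}$. By quasi-left
continuity, $\sigma_K$ is almost surely also the first time when $S[0,t]$
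meets $K$. Points are polar. We have $Z(rK)=Z(K)$ and
\begin{equation}\label{eq:hit}
\pr_x(\sigma_{\cB_r}<\infty)\le C(r/|x|)^{d-\alpha}\,,\qquad
Z_x(\cB_r)\ge c\quad\mbox{if }|x|\ge2r\,.
\end{equation}
The variable $\sup_{t\le1}|X_t-X_0|$ has moments of all orders less than
$\alpha$. For $|x|<r$ the density of $X_{\tau_r}$ is a constant multiple of
\begin{equation}\label{eq:poisson}
(r^2-|x|^2)^{\alpha/2}(|y|^2-r^2)^{-\alpha/2}|x-y|^{-d}\,,\qquad|y|>r\,.
\end{equation}
Integration in the radius gives, for $w\ge0$,
\begin{equation}\label{eq:avg}
\frac1r\int_r^{2r}\ex_xw(X_{\tau_t})\,dt\le Cr^\alpha\Lambda_rw\,,
\qquad|x|\le r/2\,.
\end{equation}
The process leaves a ball by a jump. Therefore, for $|x|<r$, $g\ge0$ and
predictable $W\ge0$, the compensation formula reads
\begin{equation}\label{eq:levy}
\ex_x[W_{\tau_r}g(X_{\tau_r})]
=\ex_x\int_0^{\tau_r}W_t\int_{|y|\ge r}g(y)\nu(y-X_t)\,dy\,dt\,.
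\end{equation}
If $\varsigma\le\tau_r$ is a stopping time, then
\begin{equation}\label{eq:dynkin}
\pr_x(\varsigma=\tau_r)\le Cr^{-\alpha}\ex_x\varsigma\,,\qquad|x|\le r/2\,.
\end{equation}
Indeed, let $r=1$ and take $\varphi\in C_c^\infty(B_1)$ with
$0\le\varphi\le1$ and $\varphi=1$ on $B_{1/2}$. By Dynkin's formula the left
side is at most
$\ex_x[1-\varphi(X_\varsigma)]\le\|\Delta^{\alpha/2}\varphi\|_\infty\ex_x\varsigma$.

The Green function of the complement of a closed set $F$ is
\begin{equation}\label{eq:hunt}
G_{F^c}(x,y)=G(x,y)-\ex_x[G(X_{\sigma_F},y);\,\sigma_F<\infty]\,,
\qquad x\notin F\,.
\end{equation}
Let $g_D=G_D/G$ and $x^*=x/|x|^2$. The function $g_D$ is symmetric on
$D\times D$, and the Kelvin transformation \cite{BZ} gives
$g_D(x,y)=g_{D^*}(x^*,y^*)$ for open $D$. If $F$ is compact, then by
(\ref{eq:hunt}) we have $g_{F^c}(x,y)\to Z_x(F)$ as $|y|\to\infty$,
uniformly for bounded $x\notin F$.

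The equilibrium measure $\omega_K$ of a compact set $K$ does not charge
polar sets. Its potential $G\omega_K$ is at most $1$, and it equals $1$ on
$K$ outside a polar set.

\section{Separation and escape probabilities}\label{sec:escape}

A measurable function $\Phi$ on compact sets, with values in $[0,1]$, is
called {\it decreasing}\/ if $\Phi(K)\ge\Phi(K')$ whenever $K\subset K'$.
The first lemma says that under any decreasing weight the place of exit
from a ball can be prescribed at a bounded cost.

\begin{lemma}\label{l:sep}
Fix $T>0$, $0\le\theta<\alpha$ and a ball $U\subset B_1^c$. For
$|x|\le1/2$ and decreasing $\Phi$ let
$I=\ex_x\int_0^{\tau_1}\Phi(S[0,t])\,dt$. With constants independent of $x$
and $\Phi$,
\begin{gather}
\ex_x\Phi(S_1)\asymp I\asymp
\ex_x[\Phi(S_1);\,\tau_1\le T,\,X_{\tau_1}\in U]\,,\label{eq:sep1}\\
\ex_x[\Phi(S_1)|X_{\tau_1}|^\theta]
+\ex_x[\Phi(S[0,T])(1+|X_T|^\theta)]\le C\,\ex_x\Phi(S_1)\,.\label{eq:sep2}
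\end{gather}
\end{lemma}

\begin{proof}
By considering level sets we may assume that $\Phi$ takes the values $0$
and $1$. Let $\varsigma=\tau_1\wedge\inf\{t:\Phi(S[0,t])=0\}$, so that
$I=\ex_x\varsigma$. If $\Phi(S_1)=1$ then $\varsigma=\tau_1$. Hence
$\ex_x\Phi(S_1)\le CI$ by (\ref{eq:dynkin}). The Markov property gives
$\pr_x(\varsigma>t+T)\le(1-c)\pr_x(\varsigma>t)$, and so
$I\le C\int_0^T\pr_x(\varsigma>t)\,dt$. By (\ref{eq:levy}) this is at most a
constant times the last expression in (\ref{eq:sep1}). This proves
(\ref{eq:sep1}).

For the first term in (\ref{eq:sep2}) we apply (\ref{eq:levy}) on the event
$|X_{\tau_1}|\ge2$, which contributes at most $CI$ because $\theta<\alpha$.
In the second term the event $\tau_1>T$ contributes at most
$2\pr_x(\varsigma\ge T)\le2I/T$. On the event $\tau_1\le T$ we have
$\Phi(S[0,T])\le\Phi(S_1)$, and the strong Markov property at $\tau_1$
reduces the estimate to the first term.
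\end{proof}

We apply (\ref{eq:sep1}) to the indicator of missing $K$. By scaling and
(\ref{eq:hit}),
\begin{equation}\label{eq:Zs}
Z(K)\asymp\pr_0(S_r\cap K=\emptyset)\asymp
r^{-\alpha}\ex_0(\sigma_K\wedge\tau_r)\,,\qquad
K\subset\cB_r\setminus\{0\}\,.
\end{equation}
In particular $Z(K)>0$ if $0\notin K$. In this case we write
$Z(F\,|\,K)=Z(K\cup F)/Z(K)$.

Fix a compact set $K$. Let $\mathcal H_r$ be the space of bounded functions
$w$ which vanish on $K$ and satisfy
$w(x)=\ex_xw(X_{\sigma_K\wedge\tau_t})$ for $|x|<t\le r$. For such $w$ let
$$
\phi_r(x)=\int_{|y|\ge2r}w(y)\nu(y-x)\,dy\,,\qquad x\in B_r\,.
$$
We say that $w\in\mathcal C_r$ if $w\in\mathcal H_r$, $w\ge0$ on $B_{2r}$,
and $r|\nabla\phi_r|\le2(d+\alpha)\phi_r$ on $B_r$. Since
$|\nabla\nu(y)|=(d+\alpha)\nu(y)/|y|$, every nonnegative
$w\in\mathcal H_r$ belongs to $\mathcal C_r$. Other elements of
$\mathcal C_r$ may change sign outside $B_{2r}$.

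\begin{lemma}\label{l:cone}
Let $w\in\mathcal C_r$, $r'=r/32$ and $\Lambda=\Lambda_{r/8}w$. Then
$\Lambda\ge0$ and
$$
w(x)\asymp\Lambda\,\ex_x(\sigma_K\wedge\tau_{r/8})\,,\qquad x\in B_{2r'}\,.
$$
On $B_{r'}$ we have $\phi_{r'}\asymp\Lambda$ and
$r'|\nabla\phi_{r'}|\le(d+\alpha)\phi_{r'}$.
\end{lemma}

\begin{proof}
The gradient condition gives $\phi_r\asymp\phi_r(0)=\Lambda_{2r}w\ge0$ on
$B_r$. Hence $0\le\Lambda_tw\le\Lambda$ for $r/8\le t\le2r$. Let
$|x|<t\le r$, $t\le\varrho\le2r$ and $\varsigma=\sigma_K\wedge\tau_t$. By
(\ref{eq:levy}),
\begin{equation}\label{eq:split}
w(x)=\ex_x[w(X_\varsigma);\,|X_\varsigma|<\varrho]
+\ex_x\int_0^\varsigma\Big(\phi_r(X_s)
+\int_{\varrho\le|y|<2r}w(y)\nu(y-X_s)\,dy\Big)ds\,.
\end{equation}
All the terms are nonnegative. For $\varrho=2r$ the right side is at most
$\ex_x(w\ind_{B_{2r}})(X_{\tau_t})+Cr^\alpha\Lambda$. We average over
$t\in(r/2,r)$, and (\ref{eq:avg}) gives
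\begin{equation}\label{eq:sup}
w\le Cr^\alpha\Lambda\quad\mbox{on }B_{r/4}\,.
\end{equation}
Now let $t=r/8$ and $x\in B_{2r'}$. The upper bound for $w(x)$ follows from
(\ref{eq:split}) with $\varrho=r/4$, (\ref{eq:sup}) and (\ref{eq:dynkin}).
The lower bound follows from (\ref{eq:split}) with $\varrho=r/8$.

Finally, $\phi_{r'}(x)=\phi_r(x)+\int_{2r'\le|y|<2r}w(y)\nu(y-x)\,dy$. Both
terms satisfy the asserted gradient bound on $B_{r'}$. By (\ref{eq:sup}),
$\phi_{r'}(0)=\Lambda_{r/16}w\asymp\Lambda$.
\end{proof}

\begin{lemma}\label{l:mult}
Let $r\le R$. If $K\subset\cB_r\setminus\{0\}$ and $F\subset B_R^c$ are
compact, then
$$
c\,(r/R)^\alpha Z(K)Z(F)\le Z(K\cup A(r,R)\cup F)\le Z(K\cup F)
\le CZ(K)Z(F)\,.
$$
\end{lemma}

\begin{proof}
The function $x\mapsto Z_x(K\cup F)$ belongs to $\mathcal C_r$ and is at
most $Z_x(F)$. By Lemma~\ref{l:cone} and (\ref{eq:Zs}),
$Z(K\cup F)\le CZ(K)\,r^\alpha\Lambda_{r/8}Z_\cdot(F)$. By
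Lemma~\ref{l:cone} with $K=\emptyset$,
$r^\alpha\Lambda_{r/8}Z_\cdot(F)\asymp Z(F)$. This gives the upper bound.

For the lower bound we may take $R=1$. Let $D=(\cB_1\cup F)^c$. Considering
the paths which jump from $B_r\setminus K$ to $D$ and stay there, we get
from (\ref{eq:levy}) and (\ref{eq:Zs})
$$
Z(K\cup A(r,1)\cup F)\ge c\,r^\alpha Z(K)\int_DZ_y(\cB_1\cup F)\nu(y)\,dy\,.
$$
Let $D'=D^*\cup\{0\}=B_1\setminus F^*$. For $y\in D$ we have
$Z_y(\cB_1\cup F)=\lim_{|x|\to\infty}g_D(y,x)=g_{D'}(y^*,0)$. The
substitution $v=y^*$ turns the last integral into a constant multiple of
$$
\int_{D'}G_{D'}(0,v)\,dv=\ex_0(\sigma_{F^*}\wedge\tau_1)\asymp Z(F^*)\,.
$$
Moreover, $Z(F)$ is the limit of $g_{F^c}(x,y)$ as $x\to0$ and
$|y|\to\infty$. By inversion and symmetry, $Z(F^*)=Z(F)$.
\end{proof}

We record two consequences. If $K$ is any compact set, then
Lemma~\ref{l:mult} applied to $K\cap\cB_r$ and $K\setminus B_R$ gives
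\begin{equation}\label{eq:ann}
Z(K\cup A(r,R))\ge c\,(r/R)^\alpha Z(K)\,,\qquad r\le R\,.
\end{equation}
If $K\subset\cB_1\setminus\{0\}$, $0<\rho\le1$ and $F\cap B_\rho=\emptyset$,
then $K\cup F\subset(K\cap\cB_\rho)\cup A(\rho,1)\cup(F\setminus B_1)$, and so
\begin{equation}\label{eq:cond}
c\rho^\alpha Z(F\setminus B_1)\le Z(F\,|\,K)\le CZ(F\setminus B_1)\,.
\end{equation}
In the next lemma the set between the radii $r$ and $R$ is arbitrary.

\begin{lemma}\label{l:memory}
There is $\delta_0=\delta_0(d,\alpha)>0$ with the following property. Let
$K,K',F$ be compact, $0\notin K\cup K'$,
$K\setminus\cB_r=K'\setminus\cB_r$ and $F\subset B_R^c$. Then
$$
|Z(F\,|\,K)-Z(F\,|\,K')|\le C(r/R)^{\delta_0}\,.
$$
\end{lemma}

\begin{proof}
We may assume that $R/r$ is large. Let $u(x)=Z_x(K\cup F)$ and
$v(x)=Z_x(K)$. Then $u,v\in\mathcal H_R$ and $0\le u\le v$. We claim that
there is $c_0\in(0,1)$ such that for $t\le R$,
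\begin{equation}\label{eq:contr}
w\in\mathcal C_t\quad\Longrightarrow\quad
w-c_0\frac{\Lambda_{t/8}w}{\Lambda_{t/8}v}\,v\in\mathcal C_{t'}\,,
\qquad t'=t/32\,.
\end{equation}
Indeed, let $\tilde v=(\Lambda_{t/8}w/\Lambda_{t/8}v)v$. Let
$\phi,\tilde\phi$ be the functions $\phi_{t'}$ associated with $w$ and
$\tilde v$. By Lemma~\ref{l:cone}, for small $c_0$ we have
$c_0\tilde v\le w$ on $B_{2t'}$ and $3c_0\tilde\phi\le\phi$ on $B_{t'}$. Thus
$$
t'|\nabla(\phi-c_0\tilde\phi)|\le(d+\alpha)(\phi+c_0\tilde\phi)
\le2(d+\alpha)(\phi-c_0\tilde\phi)\,,
$$
which proves (\ref{eq:contr}).

Let $r_n=32^{-n}R$, $a_0=0$ and $a_0'=1$. Suppose that $u-a_nv$ and
$a_n'v-u$ belong to $\mathcal C_{r_n}$. Their sum is $(a_n'-a_n)v$. Applying
(\ref{eq:contr}) to both, we obtain the same property for $n+1$, with
$a_{n+1}'-a_{n+1}=(1-c_0)(a_n'-a_n)$. Every $w\in\mathcal C_{r_n}$ satisfies
$w(0)\ge0$ and $\Lambda_{2r_n}w\ge0$. Therefore, for $\varrho=2r_n$,
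\begin{equation}\label{eq:ratio}
\left|Z(F\,|\,K)-\frac{\Lambda_\varrho u}{\Lambda_\varrho v}\right|
\le(1-c_0)^n\,.
\end{equation}
The same holds for $K'$ and the corresponding functions $u',v'$.

We choose $n$ so that $\varrho\asymp\sqrt{rR}$. Since
$u(x)\le\ex_xu(X_{\tau_t})$ for every $t$, (\ref{eq:avg}) gives
$u\le C\varrho^\alpha\Lambda_\varrho u$ on $\cB_r$. A path which misses
$K\cup F$ and hits $K'\cup F$ must visit $\cB_r$. By (\ref{eq:hit}),
$$
u(y)-u'(y)\le C(r/\varrho)^{d-\alpha}\varrho^\alpha\Lambda_\varrho u\,,
\qquad|y|\ge\varrho\,.
$$
We integrate against $\nu$, and then exchange $K$ and $K'$. This gives
$\Lambda_\varrho u'/\Lambda_\varrho u=1+O((r/\varrho)^{d-\alpha})$. The same
is true of $v$ and $v'$, and the lemma follows from (\ref{eq:ratio}).
\end{proof}

\section{Existence of exponents}\label{sec:exp}

We fix $k$ and $\lambda$. For $R\ge1$ we define
$$
f_R(\bx)=\ex_\bx Z(K_R\setminus B_1)^\lambda\,,\qquad
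H_R(K,\bx)=\ex_\bx Z(K_R\,|\,K)^\lambda\,.
$$

\begin{lemma}\label{l:harnack}
There is $\theta\in(0,\alpha)$ such that for all $R\ge1$ and all $\bx,\by$,
\begin{equation}\label{eq:harnack}
f_R(\bx)\le Cf_R(\by)\prod_{i=1}^k\max\big(1,\la{x^i}/\la{y^i}\big)^\theta\,.
\end{equation}
If $K\subset\cB_1\setminus\{0\}$ is compact and $|x^i|\ge1/3$ for all $i$,
then
\begin{equation}\label{eq:Hf}
H_R(K,\bx)\asymp f_R(\bx)\,.
\end{equation}
\end{lemma}

\begin{proof}
We change one starting point at a time. As a function of this point, $f_R$
has the form $f(x)=\ex_x\Phi(S_R)$ with decreasing $\Phi$. Note that
$f\le\Phi(\emptyset)$, with equality outside $B_R$. We claim that
\begin{equation}\label{eq:two}
f(x)\le Cr^\alpha\Lambda_rf\quad\mbox{if }|x|\le r/2\,,\qquad
f(x)\ge c\la{x}^\alpha\Lambda_{2\la{x}}f\,.
\end{equation}
If $2r\le R$, then $f(x)\le\ex_xf(X_{\tau_t})$ for $r<t<2r$, and the first
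bound follows from (\ref{eq:avg}). If $2r>R$, it holds because
$r^\alpha\Lambda_rf\ge c\Phi(\emptyset)$. For the second bound let
$\varsigma$ be the exit time from $B=B(x,\la{x}/2)$. The set $S_R$ is
contained in the union of $\cB$ and the set $S_R$ of the path shifted by
$\varsigma$. Also, $\cB\setminus B_1\subset A(\la{x}/2,2\la{x})$. By
(\ref{eq:ann}), $f(x)\ge c\,\ex_xf(X_\varsigma)$, and (\ref{eq:poisson})
completes the proof of (\ref{eq:two}).

It follows that $f(x)\le Cf(y)$ if $\la{x}\le\la{y}$. Next, we integrate the
second bound in (\ref{eq:two}) against $\nu$ over $r\le|x|<2r$, where
$r\ge1$. We get $\Lambda_rf-\Lambda_{2r}f\ge c\Lambda_{4r}f$, so that
$$
\Lambda_rf\ge(1+c)\Lambda_{4r}f\,.
$$
Hence for some $\theta<\alpha$ we have
$t^\alpha\Lambda_tf\le C(t/r)^\theta r^\alpha\Lambda_rf$ whenever
$t\ge r\ge1$. Together with (\ref{eq:two}) this proves (\ref{eq:harnack}).

The upper bound in (\ref{eq:Hf}) follows from (\ref{eq:cond}). If
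$|x|\ge1/3$ and $\rho<1/3$, then the strong Markov property and
(\ref{eq:hit}) give
$$
\ex_x[\Phi(S_R);\,S_R\cap B_\rho\ne\emptyset]
\le C\rho^{d-\alpha}\sup_{B_1}f\le C\rho^{d-\alpha}f(x)\,.
$$
Thus, for a small fixed $\rho$, the event $K_R\cap B_\rho=\emptyset$ carries
at least half of $f_R(\bx)$. On this event we use the lower bound in
(\ref{eq:cond}).
\end{proof}

\begin{lemma}\label{l:exp}
There is $\xi_k(\lambda)$ such that $f_R(\bo)\asymp R^{-\xi_k(\lambda)}$ for
$R\ge1$. It is concave in $\lambda$ and nondecreasing in $k$ and $\lambda$.
Moreover, $0\le\xi_k(\lambda)\le\alpha\lambda$, $\xi_k(\lambda)<k\alpha$, and
$\xi_k(l)=\xi_l(k)$ for positive integers $k,l$.
\end{lemma}

\begin{proof}
Let $q(R)=f_R(\bo)$. Let $|x^i|=1$, $R,R'\ge2$ and
$y^i=X^i_{\tau_R}/R$. By the strong Markov property and scaling,
$$
H_{RR'}(\emptyset,\bx)=\ex_\bx\big[Z(K_R)^\lambda H_{R'}(K_R/R,\by)\big]\,.
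$$
By Lemma~\ref{l:harnack} the last factor lies between $cq(R')$ and
$Cq(R')\prod_i|y^i|^\theta$. We apply (\ref{eq:sep2}) to each path in turn
and obtain $q(RR')\asymp q(R)q(R')$. Since $q$ is nonincreasing,
subadditivity and superadditivity yield $q(R)\asymp R^{-\xi_k(\lambda)}$.

Monotonicity is clear, and concavity follows from H\"older's inequality. By
(\ref{eq:ann}), $Z(K_R\setminus B_1)\ge cR^{-\alpha}$, so
$\xi_k(\lambda)\le\alpha\lambda$. If $|x^i|=R$ for all $i$ then
$f_R(\bx)=1$, and (\ref{eq:harnack}) gives $\xi_k(\lambda)\le k\theta$.
Finally, for $\lambda=l$, (\ref{eq:Zs}) shows that
$q(R)\asymp\pr(K_R\cap K_R'\subset B_1)$, where $K_R'$ is formed by $l$
further paths started at $0$. This probability is symmetric in $k$ and $l$.
\end{proof}

\section{Renewal structure}\label{sec:renewal}

In this section $\xi=\xi_k(\lambda)$ and $b\in\{2,3\}$. We assume that
$K\subset\cB_1\setminus\{0\}$ is compact and $1/3\le|x^i|\le2$. All estimates
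are uniform in $K$ and $\bx$.

In {\it step}\/ $j=1,2,\ldots$ we continue every path until it leaves
$B_{b^j}$. Let $\by_0=\bx$ and $y^i_j=b^{-j}X^i_{\tau_{b^j}}$. Path $i$ is
{\it active}\/ in step $j$ if $|y^i_{j-1}|<b$. Otherwise it does not move.
Let $\Gamma_j\subset\cB_{b^j}$ be the closure of the set visited by the
active paths in step $j$ before their exit. We put
$$
J_j=K\cup\Gamma_1\cup\ldots\cup\Gamma_j\,,\qquad
\rho_j=1\wedge\dist(0,b^{-j}\Gamma_j)\,,\qquad
Y_j=\prod_{i\ \rm active}|y^i_j|\,.
$$

We attach to each step a mark $\eta_j\in\{0,1\}$. Let $U=A(5/4,3/2)$, let
$\pi$ be the uniform law on $U^k$, and let
$\Omega=\{\by:\max_i|y^i|\le3/2\}$. If $\by_{j-1}\notin\Omega$ we set
$\eta_j=0$. Otherwise, using additional independent randomness, we set
$\eta_j=1$ with probability
$$
\prod_{i=1}^k\frac{\nu_0\ind_U(y^i_j)}
{\nu(y^i_j-b^{-j}X^i_{\tau_{b^j}-})}\,,\qquad\nu_0=\inf_{B_3}\nu\,.
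$$
Let $\F_j$ be generated by the first $j$ steps, including exit points and
marks. By (\ref{eq:levy}), $\pr(\eta_j=1\,|\,\F_{j-1})\ge c$ if
$\by_{j-1}\in\Omega$, and
\begin{equation}\label{eq:regen}
\mbox{given $\F_{j-1}$, $\Gamma_j$ and $\eta_j=1$, the law of $\by_j$ is $\pi$.}
\end{equation}
Conditionally on $\F_{j-1}$, an active path satisfies $|y^i_j|\le3/2$ with
probability at least $c$, and $|y^i_j|>t$ with probability at most
$Ct^{-\alpha}$. Both facts follow from (\ref{eq:levy}). By (\ref{eq:hit}),
$\rho_j<\rho$ with conditional probability at most $C\rho^{d-\alpha}$. Since
$\theta<\alpha$, H\"older's inequality gives
$\kappa\in(0,\delta_0\min(1,\lambda)]$ such that
\begin{equation}\label{eq:mom}
\ex[\,Y_j^{\theta+\kappa}\rho_j^{-\kappa}\,|\,\F_{j-1}]\le C\,.
\end{equation}

We have $Z(K_{b^n}\,|\,K)=z_1\cdots z_n$, where
$z_j=Z(\Gamma_j\,|\,J_{j-1})$. We now split $z_j^\lambda$ according to how
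much of the past it uses. For $0\le m<j$ let
$$
z_{j,m}=\inf_L\,Z(\Gamma_j\,|\,L\cup\Gamma_{j-m}\cup\ldots\cup\Gamma_{j-1})\,,
$$
where $L$ runs over compact subsets of $\cB_{b^{j-m-1}}\setminus\{0\}$. The
infimum is measurable: countably many $L$ suffice, because $Z$ is continuous
along decreasing sequences of compact sets. We also let $z_{j,-1}=0$ and
$z_{j,j}=z_j$. Then $z_{j,m}$ is nondecreasing in $m$, and
$$
z_j^\lambda=\sum_{m=0}^jw_{j,m}\,,\qquad
w_{j,m}=z_{j,m}^\lambda-z_{j,m-1}^\lambda\ge0\,.
$$
For $m<j$, the weight $w_{j,m}$ is a function of
$b^{-j}\Gamma_{j-m},\ldots,b^{-j}\Gamma_j$, and this function does not depend
on $j$ or $K$. By (\ref{eq:ann}) and Lemma~\ref{l:memory},
\begin{equation}\label{eq:w}
z_{j,0}\ge c\rho_j^\alpha\,,\qquad
\sum_{m'>m}w_{j,m'}\le C(b^{-m}/\rho_j)^\kappa\,.
\end{equation}

For $n\ge1$ we consider the measure
\begin{equation}\label{eq:weight}
w_{1,m_1}\cdots w_{n,m_n}\,d\pr_\bx
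\end{equation}
on the paths, the marks and the sequences $(m_1,\ldots,m_n)$ with
$0\le m_j\le j$. Its total mass is $H_{b^n}(K,\bx)\asymp b^{-\xi n}$. Let
$\Q_n$ be its normalization. We call $l\in\{1,\ldots,n-1\}$ a
{\it renewal}\/ if $\eta_l=1$ and $m_j<j-l$ for all $l<j\le n$.

\begin{lemma}\label{l:gap}
We have $\Q_n(\mbox{there is no renewal})\le Ce^{-cn}$ and
$\int\prod_{j\le n}\rho_j^{-\kappa}\,d\Q_n\le C^n$.
\end{lemma}

\begin{proof}
Let $h_j=H_{b^{n-j}}(b^{-j}J_j,\by_j)$. Under $\Q_n$, given $\F_{j-1}$ and
$m_1,\ldots,m_{j-1}$, the law of step $j$, $\eta_j$ and $m_j$ is
$w_{j,m_j}(h_j/h_{j-1})\,\pr(\,\cdot\,|\,\F_{j-1})$. Let $\hat f$ be the
value of $f_{b^{n-j}}$ at the vector obtained from $\by_j$ by replacing the
active coordinates with $0$. It is $\F_{j-1}$-measurable. By
Lemma~\ref{l:harnack}, $c\hat f\le h_j\le C\hat fY_j^\theta$. By
(\ref{eq:mom}) and (\ref{eq:w}),
$h_{j-1}=\ex[z_j^\lambda h_j\,|\,\F_{j-1}]\asymp\hat f$. Thus
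\begin{equation}\label{eq:hh}
c\le h_j/h_{j-1}\le CY_j^\theta\,.
\end{equation}
The second assertion follows from (\ref{eq:mom}) by successive
conditioning.

Call step $j$ {\it good}\/ if $m_j=0$, all active paths satisfy
$|y^i_j|\le3/2$, and, in case $\by_{j-1}\in\Omega$, also $\eta_j=1$. Let
$M_j=0$ if step $j$ is good, and $M_j=1+m_j+\lceil\log_bY_j\rceil$ otherwise.
Let $M_0=2$. The conditions on $\by_j$ and $\eta_j$ have conditional
$\pr$-probability at least $c$. This remains true if we also require
$\rho_j\ge\rho$ for a small fixed $\rho$. By (\ref{eq:w}) and (\ref{eq:hh}),
step $j$ is good with conditional $\Q_n$-probability at least $c$. By
(\ref{eq:mom}), (\ref{eq:w}) and (\ref{eq:hh}), the conditional tails of
$M_j$ are exponentially small. We may therefore couple $M_1,\ldots,M_n$ with
independent, identically distributed, integer variables $\bar M_j\ge M_j$,
which have an exponential moment and vanish with positive probability.

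We claim that $l\in\{3,\ldots,n-1\}$ is a renewal if
\begin{equation}\label{eq:free}
\bar M_j\le(|j-l|-1)_+\,,\qquad1\le j\le n\,.
\end{equation}
For a given path $i$ let $j\le l-2$ be the last step in which it was active,
with $j=0$ if there is none. Then $|y^i_{l-2}|=b^{j-l+2}|y^i_j|$. Either
$M_j=0$ and $|y^i_j|\le3/2$, or $|y^i_j|\le b^{M_j-1}\le b^{l-j-2}$. In both
cases the path is active in step $l-1$. Steps $l-1$ and $l$ are good, so
$\by_{l-1}\in\Omega$ and $\eta_l=1$. Also $m_j\le M_j<j-l$ for $j>l$. This
proves the claim.

It remains to find $l$ satisfying (\ref{eq:free}). Let
$q=\prod_{i\in\mathbf Z}\pr(\bar M_1\le(|i|-1)_+)>0$, and fix an integer $N$
so large that $2\ex[\bar M_1;\bar M_1>N]<q/(2N+1)$. For $l$ in a progression
with difference $2N+1$, the events that (\ref{eq:free}) holds for all $j$
with $|j-l|\le N$ are independent, and each has probability at least $q$. If
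such an event occurs but (\ref{eq:free}) fails, then
$\bar M_j\ge|j-l|>N$ for some $j$. This happens for at most
$\sum_{j\le n}2\bar M_j\ind_{\bar M_j>N}$ values of $l$. By Chernoff's
bounds, outside an event of probability $Ce^{-cn}$ the number of those events
which occur exceeds this sum.
\end{proof}

Let $\ell_n$ be the mass which (\ref{eq:weight}) gives to the event that
there is no renewal. Let $a_n$ be the same with the additional condition
$\eta_n=1$. We define $g_n$ and $p_n$ like $\ell_n$ and $a_n$, respectively,
but with starting points distributed by $\pi$ and with the restriction
$m_j<j$ for all $j$. These two sequences do not depend on $K$ or $\bx$. By
Lemma~\ref{l:gap} all four sequences are $O(b^{-\xi n}e^{-cn})$. We denote
their generating functions by $\ell(s),a(s),g(s),p(s)$, the sums being over
$n\ge1$.

If $l$ is a renewal, then the weights of the later steps depend only on
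$\Gamma_{l+1},\Gamma_{l+2},\ldots$ Moreover, whether $l'<l$ is a renewal is
decided by the first $l$ steps. By (\ref{eq:regen}), the strong Markov
property and scaling, the mass factorizes at renewals. Hence
\begin{equation}\label{eq:gen}
\sum_{n\ge1}H_{b^n}(K,\bx)s^n=\ell(s)+\frac{a(s)g(s)}{1-p(s)}
\end{equation}
as power series with nonnegative coefficients. The left side has radius of
convergence $b^\xi$, and the four series on the right converge in a larger
disc. It follows that
\begin{equation}\label{eq:root}
p(b^\xi)=1\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:asym}]
Since $p_1>0$, the point $b^\xi$ is the only zero of $1-p$ in the disc
$|s|\le b^\xi$, and it is simple. By (\ref{eq:gen}) and Cauchy's formula,
$b^{\xi n}H_{b^n}(K,\bx)$ converges exponentially fast, uniformly in $K$ and
$\bx$. By Lemmas~\ref{l:harnack} and~\ref{l:exp} the limit is comparable to
$1$.

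Now let $1\le|x^i|\le2$. For $1\le t<b$ we have
$H_{tb^n}(K,\bx)=H_{b^n}(K/t,\bx/t)$. Therefore
$$
R^\xi H_R(K,\bx)=\psi_b(\log R)+O(R^{-\delta})\,,\qquad b=2,3\,,
$$
where $\psi_b\asymp1$ has period $\log b$. The function
$\psi_2(t+\log3)-\psi_2(t)$ is periodic and tends to $0$ as $t\to\infty$, so
it vanishes. Thus the periods of $\psi_2$ are dense. Since $H_R$ is
nonincreasing in $R$, the function $e^{-\xi t}\psi_2(t)$ is nonincreasing.
These two facts imply that $\psi_2$ is constant.
\end{proof}

\begin{lemma}\label{l:analytic}
The function $\xi_k$ is real analytic on $(0,\infty)$.
\end{lemma}

\begin{proof}
The marks, the numbers $z_{j,m}$ and the definition of a renewal do not
depend on $\lambda$. Hence $w_{j,m}$ and $p_n$ extend to holomorphic
functions of $\lambda'$ for ${\rm Re}\,\lambda'>0$. Let
$|\lambda'-\lambda|\le\varepsilon$, where $\varepsilon$ is small. For
$m\ge1$ we have
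$w_{j,m}(\lambda')=\lambda'\int_{z_{j,m-1}}^{z_{j,m}}t^{\lambda'-1}dt$, while
$w_{j,0}(\lambda')=z_{j,0}^{\lambda'}$. In both cases
$$
|w_{j,m}(\lambda')|\le(1+\varepsilon/\lambda)\,z_{j,0}^{-\varepsilon}\,
w_{j,m}(\lambda)\le e^{C\varepsilon}\rho_j^{-\alpha\varepsilon}w_{j,m}(\lambda)\,.
$$
By Lemma~\ref{l:gap} and H\"older's inequality,
$|p_n(\lambda')|\le Cb^{-\xi n}e^{C\varepsilon n-cn/2}$. Thus
$p(s,\lambda')=\sum_np_n(\lambda')s^n$ is holomorphic near $(b^\xi,\lambda)$,
and $\partial_sp(b^\xi,\lambda)>0$. For real $\lambda'$, (\ref{eq:root})
shows that $b^{\xi_k(\lambda')}$ is the unique positive solution of
$p(s,\lambda')=1$. We conclude by the implicit function theorem.
\end{proof}

\section{Equilibrium measure}\label{sec:eq}

Let $X_0=0$, $S=S[0,1]$ and $\omega=\omega_S$. For $F=S\setminus B(x,r)$,
(\ref{eq:hunt}) gives
$$
\int G_{F^c}(x,y)\,\omega(dy)=G\omega(x)-1+Z_x(F)\,.
$$
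The function $G_{F^c}(x,\cdot)$ is at least $cr^{\alpha-d}$ on $B(x,r/2)$,
and it vanishes on $F$ outside a polar set. Therefore
\begin{gather}
\omega(B(x,r/2))\le Cr^{d-\alpha}Z_x(S\setminus B(x,r))\,,\label{eq:up}\\
Z_x(S\setminus B(x,r))\le\int_{B(x,r)}G(x,y)\,\omega(dy)
\quad\mbox{if }G\omega(x)=1\,.\label{eq:low}
\end{gather}
Seen from $X_t$, the set $S$ is the union of two independent stable
trajectories, one of them obtained by time reversal. This leads to the next
estimate.

\begin{lemma}\label{l:arms}
Fix $t_0\in(0,1/2)$ and $\lambda>0$, and let $\theta$ be as in
Lemma~\ref{l:harnack} for $k=2$. If $X^1_0=0$, $X^2_0=z$,
$t_1,t_2\in[t_0,1]$ and $r\le1$, then
$$
\ex\,Z\big((S^1[0,t_1]\cup S^2[0,t_2])\setminus B_r\big)^\lambda
\le Cr^{\xi_2(\lambda)}\la{z/r}^\theta\,.
$$
For $z=0$ the left side is at least $cr^{\xi_2(\lambda)}$.
\end{lemma}

\begin{proof}
If $|z|\le1/2$, we apply (\ref{eq:sep2}) to both paths and bound the left
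side by $Cf_{1/r}(0,z/r)$. If $|z|>1/2$, we discard the second path and apply
(\ref{eq:sep2}) to the first, which gives $Cf_{1/r}(0,2z/r)$. In both cases
Lemmas~\ref{l:harnack} and~\ref{l:exp} give the upper bound. For the lower
bound we use (\ref{eq:sep1}) to make both paths leave $B_1$ by a jump into
$A(2,3)$. With probability at least $c$ they then stay in $A(1,4)$ for a unit
of time. By (\ref{eq:ann}) the left side is at least $cf_{1/r}(\bo)$.
\end{proof}

We put $\beta(\lambda)=\lambda(d-\alpha)+\xi_2(\lambda)-\alpha$.

\begin{lemma}\label{l:cover}
Fix $t_0\in(0,1/2)$ and $\lambda,\varepsilon>0$. Almost surely, for all small
$r=2^{-n}$, the set $S[t_0,1-t_0]$ is covered by finitely many balls
$B(v_i,r)$ such that
$$
\sum_i\omega(B(v_i,2r))^\lambda\le r^{\beta(\lambda)-\varepsilon}\,.
$$
\end{lemma}

\begin{proof}
Let $\varrho=r^{1+\varepsilon/(2\alpha)}$. As centers we take the points
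$X_t$, where $t\in[t_0,1-t_0]$ either belongs to the grid
$t_0+\varrho^\alpha\mathbf Z$ or is the time of a jump longer than $\varrho$.
Consider the process with these jumps removed. Its oscillation over a grid
interval, divided by $\varrho$, has a law which does not depend on $\varrho$
and has all moments. By the Borel--Cantelli lemma all these oscillations are
less than $r/2$ for small $r$. The balls then cover $S[t_0,1-t_0]$.

To estimate the sum we use (\ref{eq:up}) and Lemma~\ref{l:arms}. At a grid
time we take $z=0$. By Mecke's formula \cite[Theorem~4.1]{LP}, the expected
sum over jump times is an integral against $\nu(z)\,dz\,dt$, with independent
forward and backward paths started at $0$ and $-z$. Thus the expected sum is
at most
$$
Cr^{\lambda(d-\alpha)+\xi_2(\lambda)}\Big(\varrho^{-\alpha}
+\int_{|z|>\varrho}\la{z/r}^\theta\nu(z)\,dz\Big)
\le Cr^{\beta(\lambda)-\varepsilon/2}\,.
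$$
Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:xi}]
We first show that $\xi_2(1)=2\alpha-d$, that is, $\beta(1)=0$. Let $\mu$ be
the occupation measure of $X$ on $[0,1]$, and let $p$ be an integer with
$\alpha/p<2\alpha-d$. For a cube $Q$ of side $t$ we have
$\int_QG(x,y)\,dy\le Ct^\alpha$. By the Markov property,
$\ex\sum_Q\mu(Q)^p\le p!\,(Ct^\alpha)^{p-1}$, the sum being over a grid of
such cubes. Summing over dyadic $t\le 2r$ we get
$$
\Big\|\sup_y\int_{B(y,r)}G(x,y)\,\mu(dx)\Big\|_{L^p(\pr)}
\le Cr^{2\alpha-d-\alpha/p}\,.
$$
In particular $\mu$ has finite energy almost surely. Hence $\omega\ne0$, and
$G\omega=1$ holds $\mu$-almost everywhere. The total mass of $\omega$ is at
most $C\sup_{t\le1}|X_t|^{d-\alpha}$, which belongs to $L^{p/(p-1)}(\pr)$. By
Lemma~\ref{l:arms}, (\ref{eq:low}) and H\"older's inequality,
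$$
cr^{\xi_2(1)}\le\ex\int Z_x(S\setminus B(x,r))\,\mu(dx)
\le Cr^{2\alpha-d-\alpha/p}\,,\qquad r\le1\,.
$$
Since $p$ can be arbitrarily large, $\beta(1)\ge0$. If $\beta(1)>0$, then
Lemma~\ref{l:cover} gives $\omega(S[t_0,1-t_0])=0$ for every $t_0$. As
$\omega$ has no atoms, this contradicts $\omega\ne0$. Thus $\beta(1)=0$.

By Lemma~\ref{l:exp}, $\xi_k(2)\ge\xi_1(2)=\xi_2(1)>0$ and $\xi_k(0+)=0$. So
$\xi_k$ is bounded and not constant, and therefore it is not affine on
$(0,\infty)$. By Lemma~\ref{l:analytic} it is not affine on any interval.
Being concave and nondecreasing, it is strictly concave and $\xi_k'>0$. The
remaining assertions are contained in Lemma~\ref{l:exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eq}]
Let $D=\beta'(1)=d-\alpha+\xi_2'(1)$. By Theorem~\ref{th:xi},
$0<\xi_2'(1)<\xi_2(1)$, which gives $d-\alpha<D<\alpha$.

Fix $\gamma>0$ and use the balls of Lemma~\ref{l:cover}. If
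$x\in B(v_i,r)$, then $B(x,r)\subset B(v_i,2r)\subset B(x,3r)$. Hence, with
$x$ ranging over $S[t_0,1-t_0]$,
\begin{align*}
\omega\{x:\omega(B(x,r))>r^{D-\gamma}\}
&\le r^{\beta(\lambda)-\varepsilon-(\lambda-1)(D-\gamma)}&&\mbox{if }\lambda>1\,,\\
\omega\{x:\omega(B(x,3r))<r^{D+\gamma}\}
&\le r^{\beta(\lambda)-\varepsilon+(1-\lambda)(D+\gamma)}&&\mbox{if }\lambda<1\,.
\end{align*}
Since $\beta(1)=0$ and $\beta'(1)=D$, both exponents are positive for
$\lambda$ close to $1$ and then $\varepsilon$ small. We apply the
Borel--Cantelli lemma to $\omega$ along $r=2^{-n}$, and let $\gamma$ and
$t_0$ tend to $0$.
\end{proof}

\section{Cut times}\label{sec:cut}

In this section $\xi=\xi_1(1)$ and $\zeta=\xi/\alpha$. Recall that
$0<\xi<\alpha$.

\begin{lemma}\label{l:pair}
Let $X_0=x\ne0$ and $X'_0=0$. Then
\begin{equation}\label{eq:pair}
\ex\big[1+|X_1-X_1'|^\xi;\ S[0,1]\cap S'[0,1]=\emptyset\big]\le C|x|^\xi\,.
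\end{equation}
If $|x|\le1/2$, then $\pr(S[0,\infty)\cap S'[0,2]=\emptyset)\ge c|x|^\xi$.
\end{lemma}

\begin{proof}
For $|x|>1/2$, (\ref{eq:pair}) holds because $\xi<\alpha$. Let $|x|\le1/2$.
By (\ref{eq:Zs}), scaling and Theorem~\ref{th:asym},
$$
\pr(S_1\cap S_1'=\emptyset)\asymp\ex_xZ(S_1)\asymp|x|^\xi\,.
$$
Applying (\ref{eq:sep2}) to both paths we get (\ref{eq:pair}). By
(\ref{eq:sep1}), with probability at least $c|x|^\xi$ we have
$S_1\cap S_1'=\emptyset$, $X'$ leaves $B_1$ by a jump into $A(2,3)$, and $X$
leaves $B_1$ by a jump into $B_8^c$. Given this, with probability at least
$c$ the path $X'$ stays in $A(3/2,4)$ for two units of time, and $X$ never
returns to $\cB_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cut}]
The estimate (\ref{eq:time}) follows from Lemma~\ref{l:pair} by scaling.

We now consider one path, started at $0$. For $I=[s,t]$ and $T\le s$ let
$\Delta_I=X_t-X_s$, $I_T=[s-T,t+T]$, and
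$$
N(I,T)=\{S[s-T,s]\cap S[t,t+T]=\emptyset\}\,.
$$
We condition on the increments inside $I$, reverse time at $s$, and rescale
(\ref{eq:pair}). This gives
\begin{equation}\label{eq:one}
\ex\big[(T^\zeta+|\Delta_{I_T}|^\xi)\ind_{N(I,T)}
\,\big|\,X_u-X_s,\ u\in I\big]\le C|\Delta_I|^\xi\,.
\end{equation}
The right side has expectation $C|I|^\zeta$. If $I\subset[t_0,1-t_0]$ has a
cut time in its interior, then $N(I,t_0)$ occurs. So the expected number of
such dyadic intervals of length $h$ is at most $Ch^{\zeta-1}$. It follows
that $\dim\mathcal T\le1-\zeta$ almost surely.

For the lower bound we consider dyadic intervals $I=[s,t]\subset[1,2]$ of
length $h$, and the events $E_I=\{S[0,s]\cap S[t,\infty)=\emptyset\}$. By
Lemma~\ref{l:pair} and (\ref{eq:one}), $\pr(E_I)\asymp h^\zeta$. Suppose that
two such intervals $I,J$ are at distance $2T\ge h$. Then $I_T$ and $J_T$ are
adjacent, their union $L$ is contained in $[1/2,5/2]$, and
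$$
E_I\cap E_J\subset N(I,T)\cap N(J,T)\cap N(L,1/2)\,.
$$
We apply (\ref{eq:one}) first to $L$, and then to $I$ and $J$. Since the
increments inside $I_T$ and $J_T$ are independent,
$$
\pr(E_I\cap E_J)\le C\,\ex\big[|\Delta_{I_T}|^\xi+|\Delta_{J_T}|^\xi;\
N(I,T)\cap N(J,T)\big]\le Ch^{2\zeta}T^{-\zeta}\,.
$$
Consequently $\pr(E_I\cap E_J)\le Ch^{2\zeta}(h+\dist(I,J))^{-\zeta}$ for all
$I,J$.

Let $\mu_h(du)=h^{-\zeta}\sum_I\ind_{E_I}\ind_I(u)\,du$ and
$0<\gamma<1-\zeta$. Uniformly in $h$, the total mass of $\mu_h$ has mean at
least $c$ and bounded second moment, and the energy
$\iint|u-v|^{-\gamma}\mu_h(du)\mu_h(dv)$ has bounded mean. By the
Paley--Zygmund and Markov inequalities and Fatou's lemma, with positive
probability a subsequence of $\mu_h$ converges weakly to a nonzero measure of
finite energy. Each point $u$ of its support is a limit of shrinking
intervals $I$ for which $E_I$ occurs. Therefore $u$ belongs to
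$$
\mathcal T_\infty=\{u>0:\ S[0,s]\cap S[t,\infty)=\emptyset
\mbox{ whenever }s<u<t\}\,.
$$
By Frostman's criterion, $\dim(\mathcal T_\infty\cap[1,2])\ge\gamma$ with
positive probability. The scaling $X\mapsto2^{1/\alpha}X_{\cdot/2}$ preserves
the law of $X$ and is mixing, because $X$ has independent increments. So
almost surely $\dim(\mathcal T_\infty\cap[2^{-n},2^{1-n}])\ge\gamma$ for some
$n\ge2$. As $\mathcal T_\infty\cap(0,1)\subset\mathcal T$, we obtain
$\dim\mathcal T=1-\zeta$.

By the uniform dimension theorem \cite{HP}, valid for $\alpha\le d$, almost
surely $\dim X(E)=\alpha\dim E$ for all Borel sets $E$ simultaneously. Thus
$\dim X(\mathcal T)=\alpha-\xi$. Finally, Theorem~\ref{th:xi} gives
$\xi_1(2)/2<\xi<\xi_1(2)=2\alpha-d$, that is, $d-\alpha<\alpha-\xi<d/2$.
\end{proof}

\section{Miscellanea}\label{sec:misc}

\begin{remark}
Since $\dim X(\mathcal T)>d-\alpha$, the set of cut points is almost surely
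not polar. By Theorem~\ref{th:eq}, the equilibrium measure is carried by a
set of smaller dimension than the trajectory.
\end{remark}

\begin{remark}
A path started outside $B_R$ does not contribute to $K_R$. Hence
(\ref{eq:harnack}) for $k+1$ paths gives
$\xi_{k+1}(\lambda)<\xi_k(\lambda)+\alpha$. Sending one path out of $B_R$ by a
single early jump has probability of order $R^{-\alpha}$. This way of
avoiding intersections is therefore negligible for every $\lambda$.
\end{remark}

We have not found the value of $\xi_1(1)$, and we do not know whether it has
a closed form. Our proofs use jumps throughout, and they give no control of
the constants as $\alpha\to2$. We conjecture that for $d=2,3$ the exponents
$\xi_k(\lambda)$ converge, as $\alpha\to2$, to the minimum of $2k$ and the
corresponding Brownian exponent.

\end{document}
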